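\documentclass[12pt, onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{definition}{\bf Definition}
\newcommand{\fin}{\hfill$\blacksquare$}
\newcommand{\Cmax}{{\cal C}_{\max}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Per-Message Reliability in Multiple Access: The Maximal Error Capacity Region Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies two-user communication over a discrete memoryless multiple access channel when the encoders are deterministic and every message pair must be recovered reliably. Dueck showed in 1978 that the resulting capacity region can be smaller than the average error region, and its characterization has been an open problem since. It is shown that no computable characterization exists. There is no algorithm that, given a channel with finite alphabets and rational transition probabilities, approximates the region to within one bit. The proof applies the Shannon rate inequalities separately to each class of codewords in a code. For a suitable channel, these inequalities force a good code to link its time slots according to prescribed local rules, and whether such rules can be approximately satisfied is known to be undecidable.
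\end{abstract}

\section{Introduction}
\label{SectionI}

The classical coding theorem for the multiple access channel averages the decoding error probability over the message pairs. Under this criterion, the capacity region has the single-letter form found by Ahlswede \cite{Ahlswede71} and Liao \cite{Liao72}. In a single user system, a small average error can be turned into a small error for every message by discarding half of the codewords. With two users this operation is not available, because the reliable message pairs need not contain a large product set.

Dueck \cite{Dueck78} showed that the difficulty is real. If the encoders are deterministic and the error probability is maximized over the message pairs, the capacity region can be strictly smaller. Determining this region has remained open; see \cite{Csiszar11}, and \cite{Kosut20}\cite{Zhang21} for more recent statements of the problem. Even for the noiseless binary adder channel only bounds are available \cite{Austrin18}, and the average error sum capacity $3/2$ was excluded only recently \cite{Zhang26}\cite{Yu26}.

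Some capacity problems are known to have no algorithmic solution. This has been shown for channels with memory \cite{Elkouss18}, for multiple access with entangled transmitters \cite{Leditzky20}, and for the exact solvability of network coding problems \cite{Li23}. In each case the computation is placed in an additional resource, namely the channel state, the entanglement, or the network. A classical memoryless channel with two transmitters and one receiver has none of these.

In this paper, we prove that the maximal error capacity region of such a channel is nevertheless uncomputable. One step of our proof has a counterpart in the random access coding approach of Luo and Ephremides \cite{Luo09}. They divide a large codebook into classes, each having its own input distribution, and they require reliability for each message vector in the operating region. Their converse then applies Fano's inequality to one thin slice of the codebook at a time, so that the rate inequalities hold class by class and cannot be averaged. In \cite{Luo09} the classes are chosen by the code designer. We let the converse choose them, by solving an optimization problem over all classes of an arbitrary code. The second order conditions of this problem show that certain statistics of the two codebooks are nearly orthogonal. We design the channel so that the cheapest way to be orthogonal is to build a finite combinatorial structure on the time slots. The undecidability of that structure comes from the work of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV24}\cite{BCV25}, which is the only result beyond textbook material that we use.

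Section \ref{SectionII} states the main theorem and the class inequality. Section \ref{SectionIII} constructs the channel and derives the main theorem from its coding theorem. Examples and remaining questions follow in Sections \ref{SectionIV} and \ref{SectionV}.

\section{Per-Message Reliability -- The General Channel}
\label{SectionII}

Consider a memoryless channel $P_{Y|X_1,X_2}$ with finite alphabets. We call it {\it rational} if its transition probabilities are rational. Logarithms, entropies and divergences are in bits, and $h(\cdot)$ is the binary entropy function.

\subsection{The Maximal Error Capacity Region}

\begin{definition}({\bf maximal error capacity region})
A code of length $N$ consists of two deterministic encoders, each mapping a message $W_j$ to a codeword $X_j^N$, and a decoder mapping $Y^N$ to a message pair. A rate pair $(R_1,R_2)$ is achievable if there is a sequence of codes whose rates have lower limits at least $R_1$ and $R_2$, and whose error probability, maximized over the message pairs, tends to zero. The closure of the set of achievable pairs is denoted by $\Cmax$. \fin
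\end{definition}

Distances between rate pairs are measured in the maximum norm. The following theorem is our main result.

\begin{theorem}\label{Theorem1}
There is an algorithm that maps each Turing machine to a rational two-user channel and a rational rate pair $\boldsymbol R$ with the following property. If the machine halts, then $\boldsymbol R\in\Cmax$. If it does not halt, then the distance from $\boldsymbol R$ to $\Cmax$ is at least $3$.

Consequently, no algorithm can output, for every rational two-user channel, a finite set of rational points within Hausdorff distance $1$ of $\Cmax$. \fin
\end{theorem}

Theorem \ref{Theorem1} is derived at the end of Section \ref{SectionIII}.

A single-letter formula of the usual kind, with computably bounded auxiliary alphabets, can be evaluated to any accuracy by a search over a grid of distributions. Theorem \ref{Theorem1} rules out every formula that can be evaluated in this way, including formulas that involve a computable number of channel uses. The restriction to deterministic encoders is essential, since randomized encoders attain the average error region under the maximal error criterion \cite{Csiszar11}.

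\subsection{Codeword Classes}

We use the word {\it class} for any probability distribution $\mu_j$ on the messages of user $j$. A class induces its own input distribution, which may be very different from that of the whole codebook.

\begin{proposition}\label{Proposition1}
Let a code have $M_1$ and $M_2$ messages and maximal error probability $P_e$. Let $W_1\sim\mu_1$ and $W_2\sim\mu_2$ be independent, where $\mu_1,\mu_2$ are arbitrary classes. Then
\begin{equation}
H(\mu_1)\le I(W_1;Y^N|W_2)+1+P_e\log M_1,
\end{equation}
and the same holds with the users exchanged. \fin
\end{proposition}

Indeed, the error probability under $\mu_1\times\mu_2$ is at most $P_e$, so Fano's inequality applies. This is the step used in the converse of \cite[Theorem 2]{Luo09}. Under the average error criterion it would be available only for classes close to the uniform ones.

\section{Per-Message Reliability -- A Channel with Local Rules}
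\label{SectionIII}

We first put the undecidable problem into a form that concerns equalities between bits. We then turn it into a channel.

\subsection{Tile Systems}

A {\it test} consists of a finite set of generators, a finite set ${\cal K}$ of nonempty reduced words in the generators and their inverses, and a family ${\cal A}$ of subsets of ${\cal K}$. A {\it finite action} assigns to each generator a permutation of a common nonempty finite set. A point $x$ is {\it accepted} if $\{w\in{\cal K}: w\mbox{ fixes }x\}$ belongs to ${\cal A}$.

\begin{theorem}[\cite{BCLV24}\cite{BCV25}]\label{Theorem2}
There is an algorithm that maps each Turing machine to a test and a rational number $\delta\in(0,1]$ with the following property. If the machine halts, some finite action has all its points accepted. If it does not halt, every finite action has at least a fraction $\delta$ of its points not accepted. \fin
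\end{theorem}

This is the halting reduction for the sofic value of a subgroup test. In \cite{BCLV24}, a test draws one of finitely many challenges at random. The form above is obtained by asking a point to pass all challenges of positive probability. We may assume ${\cal A}\neq\emptyset$, since otherwise the machine is known not to halt.

\begin{definition}({\bf tile system})
A tile has $d$ {\it cells} and $q$ {\it ports}. There is a finite set of labels, grouped into pairs $\{\lambda,\bar\lambda\}$ of distinct {\it opposite} labels. A tile system is a finite nonempty set ${\cal T}$ of {\it types}. A type $t$ gives each port a label and an ordered pair of distinct cells of the tile. It also gives each cell $k$ a {\it nominal size} $m(t,k)\in\{1,\dots,m_0\}$. \fin
\end{definition}

\begin{definition}({\bf assembly})
An assembly consists of $n\ge1$ tiles, each with a type, and a choice of {\it partner} for some of their ports. A partner is a port with the opposite label on a different tile. The choice need not be symmetric or injective. Join the first cell of each port to the first cell of its partner, and likewise the second cells. The connected components of this graph are the {\it components} of the assembly.

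A {\it defect} is either a port without a partner, or a cell whose component has more cells than its nominal size. The assembly is {\it perfect} if the partners form a perfect matching of the ports, the component of each cell has exactly its nominal size, and no component has two cells in one tile. \fin
\end{definition}

We call a tile system {\it proper} if, in every assembly, a cell whose component is smaller than its nominal size shares that component with a cell of some port without a partner.

\begin{proposition}\label{Proposition2}
From a Turing machine one can compute a proper tile system and a rational $\gamma\in(0,1]$ with the following property. If the machine halts, there is a perfect assembly. If it does not halt, every assembly of $n$ tiles has at least $\gamma n$ defects. \fin
\end{proposition}

Proposition \ref{Proposition2} is proved in Appendix \ref{AppendixA}.

\subsection{The Channel and Its Coding Theorem}

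Fix a tile system. For each label, choose a rational function $\phi_\lambda:\{0,1\}^2\to\mathbb{Q}$ with mean zero and variance one under the uniform distribution. We require that $\phi_{\bar\lambda}=-\phi_\lambda$, and that the numbers $\phi_\lambda(x)$ be distinct for distinct pairs $(\lambda,x)$. Such functions can be found by a search. In the basis of nonconstant parity functions, the moment conditions define the unit sphere of $\mathbb{R}^3$. Its rational points are dense, and the distinctness conditions remove only a nowhere dense set of choices. Note that $|\phi_\lambda|\le2$.

For $t\in{\cal T}$, $u\in\{0,1\}^d$ and a port $a$ with label $\lambda$ and cells $(k,k')$ under $t$, put $g(t,u,a)=\phi_\lambda(u_k,u_{k'})$. Put also $g(t,u,0)=0$.

Let $1/\eps$ be a large integer, and set
\begin{equation}
\tau=\eps^4,\quad \sigma=\eps^5,\quad \Lambda=\eps^{-3},\quad p=\frac{1}{2^\Lambda+q},\quad \beta=\frac2p,\quad L=p^{-3},\quad B=p^{-5}.
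\end{equation}
Thus $p$ is smaller than any fixed power of $\eps$ when $\eps$ is small. Define
\begin{equation}
b(t)=\sum_{k=1}^d\left[\tau-\frac{1-(1-\tau)^{m(t,k)}}{m(t,k)}\right],\qquad
0\le b(t)\le\frac{\tau^2}{2}\sum_{k=1}^d\big(m(t,k)-1\big).
\label{Bonus}
\end{equation}

\begin{definition}({\bf tile channel})
User 1 sends $(t,u,z_1)\in{\cal T}\times\{0,1\}^d\times\{0,1\}^B$. User 2 sends $(t',v,z_2)\in{\cal T}\times\{0,\dots,q\}\times\{0,1\}^B$. Given the inputs, the four symbols $u,v,z_1,z_2$ are delivered independently, with respective probabilities $\tau$, $\sigma$, $\rho_1/B$ and $\rho_2/B$, where
\begin{align}
\rho_1&=L\big(2+g(t,u,v)+1\{t=t'\}\big)+b(t),\nonumber\\
\rho_2&=\frac L\beta\big(2-g(t,u,v)+1\{t=t'\}\big)+\sigma\Lambda\,1\{v=0\}.
\end{align}
A symbol that is not delivered is replaced by an erasure. The output consists of the four resulting symbols. \fin
\end{definition}

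The channel is rational, and $0\le\rho_j/B\le6p^2$ for small $\eps$. We refer to $z_1,z_2$ as {\it packets}. Define
\begin{equation}
C_1=3L+\tau d,\qquad C_2=3L+\beta\sigma\log\frac1p,\qquad C^*=C_1+C_2-q\eps^7.
\end{equation}

\begin{theorem}\label{Theorem3}
From a proper tile system and a rational $\gamma\in(0,1]$ one can compute $\eps_0>0$ such that the following statements hold for the tile channel whenever $\eps\le\eps_0$.

First, if there is a perfect assembly, then $\Cmax$ contains
\begin{equation}
\boldsymbol R^*=\left(C_1-\eps^9,\ \frac{C_2-q\eps^7-\eps^9}{\beta}\right).
\end{equation}

Second, if every assembly of $n$ tiles has at least $\gamma n$ defects, for all $n$, then every point of $\Cmax$ satisfies
\begin{equation}
R_1+\beta R_2\le C^*-\gamma\eps^8/4.
\label{Converse}
\end{equation}
\fin
\end{theorem}

The achievability part is proved in Appendix \ref{AppendixB}, and the converse part in Appendix \ref{AppendixC}.

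The construction can be read as a list of priorities in the objective $R_1+\beta R_2$, with each time slot acting as a tile. The packets carry most of the rate. To protect them, the users must agree on a type for each slot. They must also keep the sum of $g$ nearly constant over the message pairs, because user 1 is limited by its smallest value and user 2 by its largest.\footnote{Pairs of codes with a constant inner product were studied by Ahlswede, El Gamal and Pang \cite{AEP84}. Their extremal example pairs up the coordinates, and the same cancellation is used here.} The next priority is that each $u$ be nearly uniform and that user 2 use each port with probability about $p$. Each use of a port must then be cancelled in other slots. This redundancy has a cost of order $\eps^7$, which is least when a single port does the cancelling. That port is the partner. Finally, user 1 pays a cost of order $\eps^8$ for each repetition of a bit, and $b(t)$ refunds only the nominal repetitions.

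We can now derive Theorem \ref{Theorem1}. Given a machine, apply Proposition \ref{Proposition2} and choose $\eps\le\min\{\eps_0,\gamma/16\}$. If the machine halts, then $\boldsymbol R^*\in\Cmax$. Otherwise, since $R_1^*+\beta R_2^*=C^*-2\eps^9$, inequality (\ref{Converse}) places $\boldsymbol R^*$ at distance at least $\eta=\gamma\eps^8/(8+8\beta)$ from $\Cmax$. Regard $j=\lceil4/\eta\rceil$ channel uses as one use of a new rational channel, whose region is $j\Cmax$. Compute a nonnegative rational pair $\boldsymbol R\le j\boldsymbol R^*$ within distance $1$ of $j\boldsymbol R^*$. This pair has the stated property. An approximation of the region within distance $1$ would distinguish the two cases, and would therefore solve the halting problem.

\section{Simple Examples}
\label{SectionIV}

Two small tile systems show how the channel responds to its rules.

{\bf Example 1: } Let a tile have two cells of nominal size $2$ and one port that reads both cells. Let there be two types, with labels $\lambda$ and $\bar\lambda$. This system is proper, and one tile of each type gives a perfect assembly. In the corresponding code, the types alternate. User 1 sends the same $u$ in two consecutive slots, while user 2 sends $v=1$ in both slots or in neither. The two values of $g$ cancel for every message pair.

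{\bf Example 2: } Remove the second type from Example 1. No port can now have a partner, so (\ref{Converse}) holds with $\gamma=1$. On the other hand, let both users send the remaining type, let $u,z_1,z_2$ be uniform, and let $v=1$ with probability $p$, all independently. Then $g$ has mean zero, $I(X_1;Y)\ge C_1$ and $\beta I(X_2;Y)\ge C_2$. Hence the average error region reaches the weighted sum $C_1+C_2>C^*$. This is an instance of Dueck's phenomenon.

\section{Further Discussions}
\label{SectionV}

Theorem \ref{Theorem1} concerns the family of all finite channels. The alphabets in our construction are very large and grow with the machine. The result does not exclude a formula for a particular channel, such as the binary adder channel, or for a restricted family.

Two related questions are not answered here. The weight $\beta$ in (\ref{Converse}) depends on the channel, and we have not shown that the unweighted sum capacity is uncomputable. We have also used channel noise to reward a user for keeping a redundant symbol random. The argument therefore does not cover deterministic channels, for which $\Cmax$ is the zero error region.

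\section{Conclusion}

We showed that the capacity region of the two-user discrete memoryless multiple access channel, with deterministic encoders and the maximal error criterion, cannot be computed even to within one bit. Requiring reliability for each message pair imposes a rate inequality on each class of codewords. These inequalities together are strong enough to express an undecidable system of local rules, so the region has no general formula of the Ahlswede--Liao kind.

\appendices

\section{Proof of Proposition \ref{Proposition2}}
\label{AppendixA}

Take the test and the number $\delta$ from Theorem \ref{Theorem2}.

{\bf Step 1 (Involutions): }
Replace each generator by a word $ee'$ in two new letters, and its inverse by $e'e$. We regard ${\cal K}$ as a set of words in these letters, and we let letters act on the right as involutions. Every such action defines an action of the original generators. Conversely, every permutation of a finite set is a product of two involutions. After taking two copies of the set and letting each involution also exchange the copies, no letter has a fixed point, and the generators act on each copy as before. Hence, if the machine halts, there is an action by involutions without fixed points in which all points are accepted.

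Let $\ell\ge2$ bound the lengths of the words in ${\cal K}$. Let ${\cal W}$ be the set of all words in the letters of length at most $\ell$, including the empty word $\emptyset$.

{\bf Step 2 (The tile system): }
A tile has cells $(e,1)$ and $(e,2)$ for each letter $e$. It also has a cell $(w,r)$ for each word $w=w_0\cdots w_{m-1}$ with $2\le m\le\ell$ and each $r$ modulo $m$. A type consists of a function $\alpha:{\cal W}\to\{1,\dots,|{\cal W}|\}$ and flags $f(w,r)\in\{0,1\}$, subject to three conditions.
\begin{itemize}
\item For each letter $e$, $\alpha(e)\ne\alpha(\emptyset)$.
\item The set $\{w\in{\cal K}:\alpha(w)=\alpha(\emptyset)\}$ belongs to ${\cal A}$.
\item $f(w,0)=1$ if and only if $\alpha(w)=\alpha(\emptyset)$ and $\alpha$ takes distinct values on the $|w|$ proper prefixes of $w$.
\end{itemize}
We call $\alpha(\emptyset)$ the {\it name} of the tile. The cells $(e,1),(e,2)$ have nominal size $2$. The cell $(w,r)$ has nominal size $|w|$ if $f(w,r)=1$, and $1$ otherwise. There are three kinds of ports.
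\begin{itemize}
\item Port $E_e$ has cells $(e,1),(e,2)$. Its label is $(e,A,A')$, where $A=(\alpha(w))_{|w|<\ell}$ and $A'=(\alpha(ew))_{|w|<\ell}$. The opposite label is $(e,A',A)$, which is different by the first condition.
\item Port $F_{w,r}$ has label $(w,r,f(w,r),+)$ and first cell $(w_r,1)$. Its second cell is $(w,r)$ if $f(w,r)=1$, and $(w_r,2)$ otherwise.
\item Port $F'_{w,r}$ has label $(w,r,f(w,r+1),-)$ and first cell $(w_r,1)$. Its second cell is $(w,r+1)$ if $f(w,r+1)=1$, and $(w_r,2)$ otherwise.
\end{itemize}
For the last two kinds, opposite labels differ only in the sign.

The system is proper. A letter cell is isolated only if $E_e$ has no partner. From a flagged cell $(w,r)$, the partner of $F_{w,r}$ leads to a flagged cell $(w,r+1)$. Repeating this, we either meet a port without a partner or find $|w|$ distinct cells in the component.

{\bf Step 3 (The halting case): }
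Take the action from Step 1, with one tile for each point. By greedy coloring, choose names in $\{1,\dots,|{\cal W}|\}$ so that distinct points joined by a word of ${\cal W}$ have distinct names. Let $\alpha_x(w)$ be the name of $xw$. Write $x=yw_0\cdots w_{r-1}$, and set $f_x(w,r)=1$ exactly when the walk from $y$ along $w$ returns to $y$ and visits $|w|$ distinct points. These data are valid types.

Match $E_e$ at $x$ with $E_e$ at $xe$, and $F_{w,r}$ at $x$ with $F'_{w,r}$ at $xw_r$. The labels are opposite. For $r=|w|-1$ this uses the fact that $w$ fixes $y$ if and only if it fixes $yw$. Each component is now a pair of letter cells, an isolated cell without a flag, or the set of flagged cells along a closed walk through distinct points. The assembly is perfect.

{\bf Step 4 (The non-halting case): }
Take any assembly of $n$ tiles, and call a tile {\it good} if it carries no defect. The component of a cell $(e,1)$ contains only cells $(e,1)$. Let $e$ exchange two tiles when their cells $(e,1)$ form a component of size $2$, and let it fix all other tiles. This defines an action by involutions.

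If $x$ is good, each port of $x$ with first cell $(e,1)$ has its partner on $xe$. The label of $E_e$ then gives $\alpha_x(ew)=\alpha_{xe}(w)$ for $|w|<\ell$. Hence, along a walk of length at most $\ell$ through good tiles, $\alpha_x(w)$ is the name of $xw$.

We claim that such a walk $x_0,\dots,x_m$ is closed whenever its ends have the same name, and we use induction on $m$. The case $m=0$ is trivial, and the first condition on types excludes $m=1$. Suppose that $x_i$ and $x_j$ have the same name for some $i<j<m$. Then $x_i=x_j$ by induction. Removing this loop and using induction again gives $x_m=x_0$. If there is no such pair, the word $w$ of the walk has $f_{x_0}(w,0)=1$. Following the ports $F_{w,r}$ shows that the cells $(w,r)$ at $x_r$, $0\le r<m$, and the cell $(w,0)$ at $x_m$ lie in one component. Since $x_0$ is good, this component has at most $m$ cells, and so $x_m=x_0$.

If $xw$ is good for all $w\in{\cal W}$, it follows that a word $w\in{\cal K}$ fixes $x$ exactly when $\alpha_x(w)=\alpha_x(\emptyset)$. Such a point is accepted. Each word acts as a permutation, so the number of other points is at most $|{\cal W}|$ times the number of defects. Theorem \ref{Theorem2} gives the proposition with $\gamma=\delta/|{\cal W}|$. \fin

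\section{Proof of Theorem \ref{Theorem3}: Achievability}
\label{AppendixB}

In this appendix and the next, constants in $O(\cdot)$ depend only on the tile system and the functions $\phi_\lambda$, and can be computed from them. Each assumption that $\eps$ is small compares such constants, or $\gamma$, with explicit functions of $\eps$. The threshold $\eps_0$ is therefore computable.

Take a perfect assembly of $n$ tiles, and divide time into blocks of $n$ slots. In each block, both users send the types of the assembly. Each user splits its message into two parts, one carried by $u$ or $v$ and the other by the packets.

{\bf Step 1 (The symbols $u$ and $v$): }
Let the block $U$ assign an independent uniform bit to each component. A component of size $m$ meets $m$ tiles, so its bit is delivered with probability $1-(1-\tau)^m$. By (\ref{Bonus}), the mutual information between $U$ and its delivered part is $n\tau d-\sum_ib(t_i)$.

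To generate the block $V$, select each of the $qn/2$ matched port pairs independently with probability $p$. Keep a selected pair if no other selected pair shares a tile with it. Let $V_i$ be the port of the kept pair at tile $i$, or $0$ if there is none. A pair is selected but not kept with probability at most $2qp^2$. Whether it is kept can be read from either of its two tiles. Since the selections are independent, the mutual information between $V$ and its delivered part is at least
\begin{equation}
\frac{qn}{2}(2\sigma-\sigma^2)\big(h(p)-h(2qp^2)\big).
\end{equation}
Also $\Pr\{V_i=0\}\ge1-qp$.

Each of these two erasure channels involves only one user. The single user coding theorem, applied to blocks, attains the two rates with vanishing maximal error. The codewords can be taken to have empirical block distributions tending to those of $U$ and $V$, and to use only blocks in their supports.

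{\bf Step 2 (The packets): }
The two ports of a kept pair have opposite labels and read equal bits. Hence $g$ sums to zero in every block, for every message pair. The time averages of $\rho_1$ and $\rho_2$ are therefore asymptotically at least
\begin{equation}
\bar\rho_1=3L+\frac1n\sum_ib(t_i),\qquad \bar\rho_2=\frac{3L}{\beta}+\sigma\Lambda(1-qp),
\end{equation}
uniformly over the message pairs. By Chebyshev's inequality, there is $k=N\bar\rho_j/B-o(N)$ such that at least $k$ packets of user $j$ are delivered with probability tending uniformly to one. Greedy selection gives at least $2^{Bk}/\binom Nk$ packet sequences, no two of which agree in $k$ positions. Any $k$ delivered packets identify the sequence. The packets thus support the rate $\bar\rho_j-h(6p^2)$.

{\bf Step 3 (The rates): }
For user 1 the total is $C_1-h(6p^2)\ge R_1^*$. For user 2, define the distribution
\begin{equation}
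\nu(0)=2^\Lambda p=1-qp,\qquad \nu(a)=p\quad(1\le a\le q).
\label{Nu}
\end{equation}
We have $\log(1/p)-\Lambda(1-qp)=H(\nu)\le qh(p)$. The total rate of user 2 is therefore at least
\begin{equation}
\frac{C_2}{\beta}-\frac{q\sigma^2h(p)}{2}-O(p^2\Lambda).
\end{equation}
Since $h(p)=p(\Lambda+O(1))$ and $\sigma^2\Lambda=\eps^7$, this is at least $(C_2-q\eps^7-O(\eps^{10}))/\beta\ge R_2^*$. \fin

\section{Proof of Theorem \ref{Theorem3}: Converse}
\label{AppendixC}

Suppose that (\ref{Converse}) fails. Then there are codes with arbitrarily large $N$ and arbitrarily small maximal error such that
\begin{equation}
\log M_1+\beta\log M_2\ge N(C^*-\gamma\eps^8/4).
\label{Assumption}
\end{equation}
The codewords of each user are distinct, so $N^{-1}\log M_j$ is bounded. We may therefore fix a code with $1+P_e\log M_j\le Np^2$ for $j=1,2$. We will obtain from it an assembly of $N$ tiles with too few defects.

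{\bf Step 1 (The class inequalities): }
Let $\mu=(\mu_1,\mu_2)$ be any pair of classes. Denote the resulting symbols in slot $i$ by $T_i,U_i$ and $T_i',V_i$. Define vectors in $\mathbb{R}^{Nq}$, indexed by the ports $(i,a)$, by
\begin{equation}
\Phi_{ia}=g(T_i,U_i,a),\qquad \Psi_{ia}=1\{V_i=a\}.
\end{equation}
They are independent, and $\sum_ig(T_i,U_i,V_i)=\langle\Phi,\Psi\rangle$. Put
\begin{equation}
F(\mu)=\langle E\Phi,E\Psi\rangle,\qquad \Theta=\sum_i\Pr\{T_i\ne T_i'\}.
\end{equation}
Let $S_s$ contain each slot independently with probability $s$, independently of the messages. Define the losses
\begin{equation}
D_1=N\tau d-H(U_{S_\tau}|S_\tau),\qquad
D_2=\sigma\sum_iE\log\frac1{\nu(V_i)}-H(V_{S_\sigma}|S_\sigma).
\end{equation}
Differentiating the entropies with respect to $s$, as in the area theorem for erasure channels \cite{Ashikhmin04}, gives
\begin{align}
D_1&=\sum_i\int_0^\tau\big[d-H(U_i|U_{S},S)\big]\,ds,\label{Area1}\\
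D_2&=\sum_i\int_0^\sigma E\,D\big(P_{V_i|V_{S},S}\,\|\,\nu\big)\,ds,\label{Area2}
\end{align}
where $S=S_s\setminus\{i\}$ in the $i$th term. All integrands are nonnegative.

The delivery patterns of $u$ and $v$ are independent of the messages. The two delivery patterns of the packets have total entropy at most $2Nh(6p^2)$. Given all four patterns and $W_2$, the output is determined by the delivered $u$ symbols and the delivered packets of user 1. These packets have conditional entropy at most $\sum_iE\rho_1$. The same reasoning applies to user 2, for which (\ref{Nu}) gives $\log(1/\nu(v))+\Lambda1\{v=0\}=\log(1/p)$. Proposition \ref{Proposition1} therefore yields
\begin{align}
H(\mu_1)&\le NC_1+LF(\mu)-L\Theta-D_1+\sum_iEb(T_i)+O(Np\Lambda),\label{Class1}\\
\beta H(\mu_2)&\le NC_2-LF(\mu)-L\Theta-\beta D_2+O(Np\Lambda).\label{Class2}
\end{align}

{\bf Step 2 (The choice of classes): }
Let $\mu^0$ be the pair of uniform classes, and let
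\begin{equation}
\Delta(\mu)=\log M_1-H(\mu_1)+\beta\big(\log M_2-H(\mu_2)\big).
\end{equation}
Choose $\mu$ to maximize the continuous function\footnote{The second term bounds a covariance matrix at a small cost in entropy. This tradeoff is familiar from measure decompositions such as that of Eldan \cite{Eldan20}.}
\begin{equation}
p^{-2}F(\mu)+\eps^9\|E\Phi\|^2-\Delta(\mu).
\label{Objective}
\end{equation}
Add (\ref{Class1}) at $\mu^0$ to (\ref{Class2}) at $\mu$. With (\ref{Assumption}), this gives $L(F(\mu)-F(\mu^0))\le\Delta(\mu)+O(N)$. Comparing the values of (\ref{Objective}) at $\mu$ and $\mu^0$, we get
\begin{equation}
\Delta(\mu)\le p\big(\Delta(\mu)+O(N)\big)+4qN\eps^9,
\end{equation}
and hence $\Delta(\mu)=O(N\eps^9)$. From now on, all random variables have their distributions under this $\mu$. Adding (\ref{Class1}) and (\ref{Class2}), we obtain
\begin{equation}
2L\Theta+D_1-\sum_iEb(T_i)+\beta D_2\le N\big(q\eps^7+\gamma\eps^8/4+O(\eps^9)\big).
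\label{Budget}
\end{equation}

Let $K$ and $G$ be the covariance matrices of $\Phi$ and $\Psi$. Both maximizing classes have full support, because entropy has an infinite inward derivative at the boundary of a simplex. For $y,y'\in\mathbb{R}^{Nq}$ and small real $x$, multiply $\mu_1$ by $1+x\langle y,\Phi-E\Phi\rangle$ and $\mu_2$ by $1+x\langle y',\Psi-E\Psi\rangle$. The coefficient of $x^2$ in (\ref{Objective}) cannot be positive. Since $2\ln2>1$, this implies
\begin{equation}
p^{-2}y^TKGy'+\eps^9\|Ky\|^2\le y^TKy+\beta\,y'^TGy'.
\end{equation}
Setting $y'=0$ bounds the operator norm of $K$. Dropping the second term and optimizing the scale of $y'$ gives $\|K^{1/2}G^{1/2}\|\le2p^2\sqrt\beta$. Thus
\begin{equation}
\|K\|\le\eps^{-9},\qquad \mbox{tr}(KG)\le8qNp^3.
\label{Orthogonal}
\end{equation}

{\bf Step 3 (The assembly): }
Let $t_i$ be a most likely value of $T_i$. By independence, $\Pr\{T_i\ne t_i\}\le\Pr\{T_i\ne T_i'\}$. Call slot $i$ {\it regular} if $\Pr\{T_i\ne t_i\}\le\eps$ and $U_i$ is within total variation distance $\eps$ of uniform. Let $n_0$ be the number of irregular slots. In a regular slot,
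\begin{equation}
|E\Phi_{ia}|\le8\eps,\qquad |\mbox{Var}(\Phi_{ia})-1|\le9\eps.
\label{Moments}
\end{equation}

Call two ports in different regular slots {\it twins} if their entry in $K$ is at most $-1+11\eps$. For twins $(i,a)$ and $(j,a')$, we have $E(\Phi_{ia}+\Phi_{ja'})^2=O(\eps)$. The sum takes values in a fixed finite set. With probability $1-O(\eps)$, it is therefore zero while $T_i=t_i$ and $T_j=t_j$. The values $\phi_\lambda(x)$ are distinct, so the two ports have opposite labels under $t_i$ and $t_j$. For the same reason, the bits in their corresponding cells agree with probability $1-O(\eps)$.

Form an assembly with types $t_1,\dots,t_N$ by giving each port one of its twins as partner, if it has any. Let $n_1$ be the number of ports in regular slots that have no twin. Let $n_2$ be the number of cells whose component exceeds their nominal size. By hypothesis,
\begin{equation}
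qn_0+n_1+n_2\ge\gamma N.
\label{Defects}
\end{equation}

{\bf Step 4 (Cancellation of the symbols of user 2): }
We use the following consequence of the variational formula for divergence. For distributions $P,Q$ and a real function $\psi$,
\begin{equation}
(\ln2)D(P\|Q)\ge E_P\psi+1-E_Qe^\psi.
\label{Variational}
\end{equation}
Taking $\psi=(\ln2)1\{v\ne0\}$ gives $\Pr\{V_i\ne0\}\le2qp+D(P_{V_i}\|\nu)$. By (\ref{Area2}) and convexity, $\sum_iD(P_{V_i}\|\nu)\le D_2/\sigma$. By (\ref{Budget}), $D_2=O(Np\eps^7)$. Every set $J$ of slots therefore satisfies
\begin{equation}
\sum_{i\in J}\Pr\{V_i\ne0\}\le2qp|J|+O(Np\eps^2).
\label{Occupancy}
\end{equation}
In particular, $E\|\Psi\|^2=O(Np)$.

By (\ref{Orthogonal}), $E\|K(\Psi-E\Psi)\|^2\le\|K\|\,\mbox{tr}(KG)=O(Np^3\eps^{-9})$. Hence the expected number of entries of $K(\Psi-E\Psi)$ with magnitude above $\eps/2$ is $O(Np\eps^2)$. Also $\|KE\Psi\|^2=O(Np\eps^{-18})$, so at most $N\eps^2$ slots contain an entry of $KE\Psi$ with magnitude above $\eps/2$. Applying (\ref{Occupancy}) to these slots, we conclude that
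\begin{equation}
\sum_{i,a}\Pr\{V_i=a,\ |(K\Psi)_{ia}|>\eps\}=O(Np\eps^2).
\label{Cancel}
\end{equation}

For a port $(i,a)$ in a regular slot and $j\ne i$, let $\xi_j=K_{(i,a),(j,V_j)}$, with $\xi_j=0$ if $V_j=0$. If $V_i=a$ and $|(K\Psi)_{ia}|\le\eps$, then (\ref{Moments}) gives $\sum_{j\ne i}\xi_j\le-1+10\eps$. The next proposition bounds the probability that a sparse sample of the slots reveals this cancellation.

\begin{proposition}\label{Proposition3}
Let $0<s,\eps\le1/160$, and let finitely many real numbers $\xi_j$ have sum at most $-1+10\eps$. Call $j$ {\it large} if $|\xi_j|\ge s\eps$. Let $S$ contain each index independently with probability $s$. Then
\begin{equation}
\Pr\Big\{\Big|\sum_{j\in S}\xi_j\Big|\ge s\eps/2\Big\}\ge s(1-s).
\end{equation}
The bound improves to $2s(1-s)$ unless there is exactly one large index $j$ and it satisfies $\xi_j\le-1+11\eps$. \fin
\end{proposition}

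Proposition \ref{Proposition3} is proved in Appendix \ref{AppendixD}.

Fix $s\in[\eps\sigma,\sigma]$. For a port $(i,a)$ in a regular slot, let ${\cal E}_{ia}$ be the event $|\sum_{j\in S_s\setminus\{i\}}\xi_j|\ge s\eps/2$. Put $c_{ia}=1$ if the port has a twin, and $c_{ia}=2$ otherwise.

Condition on $V$, and consider the ports in regular slots with $V_i=a$ and $|(K\Psi)_{ia}|\le\eps$. Proposition \ref{Proposition3} gives ${\cal E}_{ia}$ probability at least $c_{ia}s(1-s)$, except possibly when the only large index $j$ is irregular and has $\xi_j\le-1+11\eps$. Suppose that $k$ ports are exceptional with the same $j$. They lie in distinct slots, and their mutual covariances have magnitude below $s\eps$, since each has $j$ as its only large index. The sum of their variables $\Phi_{ia}$ thus has variance at most $2k+s\eps k^2$. Its covariance with the variable of the port used in slot $j$ is at most $-k/2$. The Cauchy--Schwarz inequality gives $k^2/4\le4(2k+s\eps k^2)$, and so $k\le64$.

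By (\ref{Occupancy}), the expected number of exceptional ports is then $O(pn_0+Np\eps^2)$. Together with (\ref{Cancel}), this gives
\begin{equation}
\sum\Pr\{V_i=a,\ {\cal E}_{ia}\}\ge s(1-s)\Big[\sum c_{ia}\Pr\{V_i=a\}-O(pn_0+Np\eps^2)\Big].
\label{Detection}
\end{equation}
Here and in Step 5, unmarked sums are over the ports in regular slots.

{\bf Step 5 (The loss of user 2): }
The events ${\cal E}_{ia}$ are rare. To see this, let $K'$ be $K$ with its $q\times q$ diagonal blocks removed, so that $\|K'\|\le2\eps^{-9}$. The sums defining the events are entries of $K'\Psi'$, where $\Psi'$ is $\Psi$ with the slots outside $S_s$ set to zero. Since $s\eps\ge\eps^7$, Markov's inequality gives
\begin{equation}
\sum\Pr\{{\cal E}_{ia}\}=O(Np\eps^{-32}).
\label{FalseAlarm}
\end{equation}

Put $\omega=(1-\eps^2)\ln(1/p)$ and $\kappa_{ia}=\omega c_{ia}s(1-s)=O(\eps^2)$. For a regular slot $i$, the integrand of (\ref{Area2}) is the divergence of the law of $(V_i,V_S,S)$ from the law in which $V_i\sim\nu$ is independent of $(V_S,S)$. Apply (\ref{Variational}) with
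\begin{equation}
\psi=\sum_{a=1}^q1\{V_i=a\}\big(\omega1\{{\cal E}_{ia}\}-\kappa_{ia}\big),
\end{equation}
and bound the integrands of the irregular slots by zero. The sum of all integrands, multiplied by $\ln2$, is at least
\begin{equation}
\sum\big[\omega\Pr\{V_i=a,{\cal E}_{ia}\}-\kappa_{ia}\Pr\{V_i=a\}\big]
+p\sum(1-e^{-\kappa_{ia}})-pe^\omega\sum\Pr\{{\cal E}_{ia}\}.
\label{ThreeTerms}
\end{equation}
By (\ref{Detection}), the first sum is at least $-\omega sp\,O(n_0+N\eps^2)$. The second term is at least $\omega sp(1-O(\eps^2))\sum c_{ia}$, where $\sum c_{ia}=q(N-n_0)+n_1$. Since $pe^\omega=p^{\eps^2}\le2^{-1/\eps}$, (\ref{FalseAlarm}) bounds the magnitude of the last term by $\omega spN\eps^2$. Hence (\ref{ThreeTerms}) is at least
\begin{equation}
\omega sp\big[qN+n_1-O(n_0+N\eps^2)\big].
\end{equation}
Integrate over $s\in[\eps\sigma,\sigma]$. Using $\omega/\ln2=\Lambda(1+O(\eps^2))$ and $\beta p\Lambda\sigma^2/2=\eps^7$, we obtain
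\begin{equation}
\beta D_2\ge\eps^7\big[qN+n_1-O(n_0+N\eps^2)\big].
\label{Loss2}
\end{equation}

{\bf Step 6 (The loss of user 1): }
For cell $k$ of slot $i$, let $\hat m_{ik}$ be the smaller of $m_0+1$ and the size of its component. Cells of irregular slots have $\hat m_{ik}=1$. For a cell of a regular slot, choose a connected set of $\hat m_{ik}$ cells containing it. By Step 3, any two of their bits agree with probability $1-O(\eps)$. Two different bits of one regular slot agree with probability at most $1/2+\eps$, so the chosen cells lie in distinct slots. Observing any one of the other $\hat m_{ik}-1$ slots leaves the bit with entropy $h(O(\eps))=O(\sqrt\eps)$. For $s\le\tau$, subadditivity over the cells gives
\begin{equation}
d-H(U_i|U_S,S)\ge s\sum_k(\hat m_{ik}-1)-O(s\sqrt\eps).
\end{equation}

If slot $i$ is irregular because of $U_i$, Pinsker's inequality shows that it contributes at least $\tau\eps^2=\eps^6$ to (\ref{Area1}). If it is irregular because of $T_i$, it contributes at least $L\eps\ge\eps^6$ to $L\Theta$. Furthermore, $\sum_iEb(T_i)\le\sum_ib(t_i)+L\Theta$. Combining these facts with (\ref{Bonus}) and (\ref{Area1}), we get
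\begin{equation}
2L\Theta+D_1-\sum_iEb(T_i)\ge\eps^6n_0+\frac{\eps^8}{2}\sum_{i,k}\big(\hat m_{ik}-m(t_i,k)\big)-O(N\eps^{17/2}).
\label{Loss1}
\end{equation}
There are $qn_0+n_1$ ports without a partner. Since the system is proper, at most $2m_0(qn_0+n_1)$ cells have a component below their nominal size. The sum over $i,k$ in (\ref{Loss1}) is therefore at least $n_2-2m_0^2(qn_0+n_1)$.

{\bf Step 7 (The contradiction): }
Add (\ref{Loss2}) and (\ref{Loss1}). The coefficient of $n_0$ is $\eps^6-O(\eps^7)$, and that of $n_1$ is $\eps^7-O(\eps^8)$. For small $\eps$, the left side of (\ref{Budget}) is thus at least
\begin{equation}
qN\eps^7+\frac{\eps^8}{2}(qn_0+n_1+n_2)-O(N\eps^{17/2})
\ge N\Big(q\eps^7+\frac{\gamma\eps^8}{2}-O(\eps^{17/2})\Big),
\end{equation}
where we used (\ref{Defects}). This contradicts (\ref{Budget}) once $\sqrt\eps$ is a sufficiently small multiple of $\gamma$. Hence (\ref{Converse}) holds. \fin

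\section{Proof of Proposition \ref{Proposition3}}
\label{AppendixD}

Let ${\cal E}$ be the event in the proposition. Suppose that there is a large index, and condition on the choices for all other indices. The two possible sums differ by at least $s\eps$, so one of them has magnitude at least $s\eps/2$. Hence $\Pr\{{\cal E}\}\ge s$.

Suppose next that there are at least two large indices. Fix two of them, and condition on the sum $r$ contributed by the remaining indices. If $|r|\ge s\eps/2$, then ${\cal E}$ occurs when neither is selected, which has probability $(1-s)^2\ge2s(1-s)$. Otherwise ${\cal E}$ occurs when exactly one is selected, which has probability $2s(1-s)$.

It remains to treat the case of no large index, and the case of one large index with $\xi_j>-1+11\eps$. In both, the entries that are not large have sum at most $-\eps$. Let $Z$ be the sum of those among them that are selected, and let $\theta^2=EZ^2$. Then $\theta\ge|EZ|\ge s\eps$, so each of these entries has magnitude at most $\theta$. By independence,
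\begin{equation}
E(Z-EZ)^4\le3\,\mbox{Var}(Z)^2+\theta^2\,\mbox{Var}(Z)\le4\theta^4,
\end{equation}
and hence $EZ^4\le8(\theta^4+4\theta^4)=40\theta^4$. The Paley--Zygmund inequality gives
\begin{equation}
\Pr\{|Z|\ge\theta/2\}\ge\frac{9}{16}\cdot\frac1{40}>\frac1{80}.
\end{equation}
The large index, if there is one, is independently left out with probability $1-s$. Therefore $\Pr\{{\cal E}\}\ge(1-s)/80\ge2s(1-s)$. \fin

\end{document}
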